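\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\ddbar}{\partial\overline\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\DSH}{{\rm DSH}}

\title{Optimal mixing rates for automorphisms of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be an automorphism of a compact K\"ahler manifold whose largest
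dynamical degree $d_p$ is attained at a single index $p$. We prove that
$d_p$ is then a simple and strictly dominant eigenvalue on $H^{p,p}$, and
we find the optimal bound, in terms of the dynamical degrees, for the rate
of mixing of the equilibrium measure. For $\Cc^2$ or d.s.h.\ observables,
every rate larger than $\max(d_{p-1},d_{p+1})/d_p$ is allowed. This is the
square of the previously known bound.
\end{abstract}

\section{Introduction}

Let $f$ be a holomorphic automorphism of a connected compact K\"ahler
manifold $(X,\omega)$ of dimension $k\geq 2$. For $0\leq q\leq k$, write
$d_q$ for the spectral radius of $f^*$ on $H^{q,q}(X,\C)$. These numbers are
the {\it dynamical degrees} of $f$. They satisfy $d_0=d_k=1$ and form a
log-concave sequence, by the inequalities of Khovanskii, Teissier and Gromov
\cite{Gromov}. We call $d_p$ {\it dominant} if $d_p>d_q$ for all $q\neq p$.
If in addition $d_p$ is an algebraically simple eigenvalue of $f^*$ on
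$H^{p,p}(X,\C)$ and the other eigenvalues have smaller modulus, $f$ is said
to have {\it simple action on cohomology}.

To an automorphism with simple action, Dinh and Sibony attached an invariant
probability measure $\mu$, its {\it equilibrium measure} \cite{DS05,DS10}.
In \cite{DSmix}, they proved that the correlations
$$I_n(\varphi,\psi):=\langle\mu,(\varphi\circ f^n)\psi\rangle
-\langle\mu,\varphi\rangle\langle\mu,\psi\rangle$$
of $\varphi\in\Cc^\beta$ and $\psi\in\Cc^{\beta'}$, with
$0<\beta,\beta'\leq 2$, are $O\big((\delta/d_p)^{n\beta\beta'/8}\big)$. Here
$\delta<d_p$ has to exceed $d_{p-1}$, $d_{p+1}$ and the moduli of the
remaining eigenvalues on $H^{p,p}(X,\C)$. Our main result removes the
conditions on the eigenvalues and gives the best possible exponent.

\begin{theorem}\label{th_main}
Let $f$ be a holomorphic automorphism of a compact K\"ahler manifold $X$
with a dominant dynamical degree $d_p$. Then $f$ has simple action on
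cohomology. Moreover, if $0<\beta,\beta'\leq 2$ and
\begin{equation}\label{eq_threshold}
\vartheta>\max\Big\{\Big(\frac{d_{p+1}}{d_p}\Big)^{\beta/2},
\Big(\frac{d_{p-1}}{d_p}\Big)^{\beta'/2}\Big\},
\end{equation}
then there is a constant $C$ such that the equilibrium measure satisfies
$$|I_n(\varphi,\psi)|\leq C\,\|\varphi\|_{\Cc^\beta}\|\psi\|_{\Cc^{\beta'}}\,\vartheta^n$$
for all $n\geq 0$, $\varphi\in\Cc^\beta(X)$ and $\psi\in\Cc^{\beta'}(X)$.
\end{theorem}

In particular, the exponent $\beta\beta'/8$ can be replaced with
$\min(\beta,\beta')/2$. Individual maps may mix faster, but as a general
statement the theorem is sharp. The threshold \eqref{eq_threshold} is
attained in every dimension and for all $\beta,\beta'$, and equality cannot
be allowed in it. The exponent obtained for $\Cc^2$ functions cannot be
improved for $\Cc^\infty$ ones. Finally, an automorphism without a dominant
degree may have no mixing invariant measure. These facts are proved in
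Remarks \ref{rk_tori}, \ref{rk_smooth} and \ref{rk_dominant}.

The first assertion of Theorem \ref{th_main} comes from the following bound,
which holds for every automorphism.

\begin{theorem}\label{th_spectrum}
Let $f$ be a holomorphic automorphism of a compact K\"ahler manifold $X$ of
dimension $k$ and let $1\leq q\leq k-1$. List the eigenvalues of $f^*$ on
$H^{q,q}(X,\C)$ with their algebraic multiplicities. Apart from one copy of
$d_q$, all of them have modulus at most $\sqrt{d_{q-1}d_{q+1}}$.
\end{theorem}

For $q=1$, and dually for $q=k-1$, this is due to Truong \cite{Truong}; see
also Cantat \cite{Cantat} and Dang--Favre \cite{DangFavre}. For general $q$
with $d_q^2>d_{q-1}d_{q+1}$, Hu and Jiang showed that the Jordan blocks for
the eigenvalues of modulus $d_q$ have size one \cite{HuJiang}. Hu then
proved, even for meromorphic maps, that
$\int(f^n)^*\omega^q\wedge\omega^{k-q}=cd_q^n+O(\eta^n)$ for every
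$\eta>\sqrt{d_{q-1}d_{q+1}}$ \cite{Hu}. These works use intersections of
$(1,1)$-classes, which need not generate $H^{q,q}(X,\C)$, and they do not
give the multiplicity of $d_q$. By Theorem \ref{th_spectrum}, the results
known for automorphisms with simple action hold as soon as there is a
dominant degree. This applies to the uniqueness of the measure of maximal
entropy \cite{DeThelinDinh}, the central limit theorem \cite{BianchiDinh}
and the equidistribution of saddle periodic points \cite{LuoZhou}.

The mixing theorem of \cite{DSmix} has been extended to d.s.h.\ observables
(differences of quasi-p.s.h.\ functions) by Wu \cite{Wu}, to mixing of all
orders by Bianchi--Dinh \cite{BianchiDinh}, to both at once by Vergamini--Wu
\cite{VergaminiWu}, and to log-H\"older observables by Vergamini
\cite{Vergamini}. All these papers assume simple action. To our knowledge,
no rate better than $(\delta/d_p)^{n/2}$ has been obtained, see
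\cite[Remark 4.6]{Vergamini}. Our method removes the square root for
d.s.h.\ observables and for all orders as well.

\begin{theorem}\label{th_multiple}
Let $f$ and $\mu$ be as in Theorem \ref{th_main}. Let $\kappa\geq 1$ be an
integer and let $\vartheta>\max(d_{p-1},d_{p+1})/d_p$. There is a constant
$C$ such that
$$\Big|\Big\langle\mu,\prod_{j=0}^\kappa\varphi_j\circ f^{n_j}\Big\rangle
-\prod_{j=0}^\kappa\langle\mu,\varphi_j\rangle\Big|
\leq C\,\vartheta^{\min_j(n_{j+1}-n_j)}\prod_{j=0}^\kappa\|\varphi_j\|_{\DSH}$$
for all d.s.h.\ functions $\varphi_j$ and all integers
$n_0\leq\cdots\leq n_\kappa$.
\end{theorem}

To prove Theorem \ref{th_spectrum}, we follow the Hodge metric on cohomology
along the path of K\"ahler forms $\omega+e^t(f^n)^*\omega$. For most $t$,
its variation is nearly governed by a representation of $\mathfrak{sl}_2$,
and the largest possible weight on $H^{q,q}$ occurs at most once because $X$
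is connected. As for mixing, the method of \cite{DSmix}, which goes back to
\cite{DinhHenon}, uses the map $(f^{-1},f)$ on $X\times X$. It gains one
factor $\delta/d_p$ for every two iterations. We stay on $X$ and iterate
forms which are not closed. By solving $\partial$- and $\dbar$-equations at
each step, we arrange that the error terms are iterated only in the
bidegrees $(p\pm1,p\pm1)$, where the growth rate is at most
$\max(d_{p-1},d_{p+1})$.

On a surface, the topological entropy is $\log d_1$ by the theorems of
Gromov and Yomdin, see \cite{Cantat}. In this case the proof reaches the
threshold up to a polynomial factor.

\begin{corollary}\label{cor_surface}
Let $f$ be an automorphism of a compact K\"ahler surface with topological
entropy $h>0$. For $0<\beta,\beta'\leq 2$, there is a constant $C$ such that
$$|I_n(\varphi,\psi)|\leq C\,\|\varphi\|_{\Cc^\beta}\|\psi\|_{\Cc^{\beta'}}\,
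(n+1)^{10}\,e^{-nh\min(\beta,\beta')/2}$$
for all $n\geq 0$, $\varphi\in\Cc^\beta$ and $\psi\in\Cc^{\beta'}$.
\end{corollary}

The symbol $\lesssim$ stands for an inequality up to a constant factor which
does not depend on the forms, functions and times under consideration.

\section{Hodge metrics and action on cohomology}\label{section_hodge}

Let $a,b$ be K\"ahler forms on $X$ and put $\omega_t:=a+e^tb$ for $t\in\R$.
The {\it Hodge metric} $h_t$ on $\mathbf H:=\bigoplus_qH^{q,q}(X,\C)$ is
given by
$$h_t(v,v):=\min_{\alpha\in v}\int_X|\alpha|^2_{\omega_t}\,\frac{\omega_t^k}{k!}.$$
The minimum is taken over the smooth closed forms in the class $v$ and is
reached at the $\omega_t$-harmonic one. The spaces $H^{q,q}(X,\C)$ are
mutually orthogonal. The metric $h_t$ is smooth in $t$, since it is computed
from the cup-product and the Lefschetz decomposition for $\{\omega_t\}$. We
refer to \cite{Demailly,Voisin} for Hodge theory.

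Theorem \ref{th_spectrum} will follow from the next proposition. A pointwise
comparison of the metrics would only give the exponent $2q$.

\begin{proposition}\label{prop_gram}
Let $1\leq q\leq k-1$ and $\eta>0$. Let $v_1,v_2\in H^{q,q}(X,\C)$ be
linearly independent and put $G(t):=\det\big(h_t(v_i,v_j)\big)_{i,j=1,2}$.
Then
$$G(s)\leq C\,e^{(2q-1+\eta)(t-s)}\,G(t)\quad\mbox{for all } s\leq t,$$
where $C$ depends only on $X$ and $\eta$, and not on $a,b,v_1,v_2$.
\end{proposition}

Let $A$ and $B$ be the operators on $\mathbf H$ given by the cup-product
with $\{a\}$ and $e^t\{b\}$. They commute. A star denotes the adjoint for
$h_t$ and a prime denotes the derivative in $t$, so $A'=0$ and $B'=B$. Put
$L:=A+B$ and $\Lambda:=L^*$. On harmonic forms, $L$ and $\Lambda$ are the
usual pointwise Lefschetz operators of $\omega_t$. Hence $H:=[L,\Lambda]$ is
the multiplication by $2q-k$ on $H^{q,q}(X,\C)$. Define
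$$Y:=[B,\Lambda],\qquad Z:=Y-[B,B^*]=[B,A^*],\qquad W:=2B-[Y,B].$$
The equations $Z=W=0$ say that $(B,Y,B^*)$ is an $\mathfrak{sl}_2$-triple.

We use the norm $\|M\|^2:=\tr(MM^*)$ for operators on $\mathbf H$. The forms
$a$ and $e^tb$ lie between $0$ and $\omega_t$, and the harmonic projection
decreases the $L^2$-norm. So the norms of $A,B$, and hence those of $Y,Z,W$,
are bounded by a constant depending only on $X$.

\begin{lemma}\label{lemma_variation}
The operator $Y$ is self-adjoint and $h_t'(v,w)=-h_t(Yv,w)$.
\end{lemma}

\begin{proof}
Fix $t$ and let $\alpha$ be the $\omega_t$-harmonic form in a class $v$.
Since $L\alpha$ and $\Lambda\alpha$ are harmonic, we have
\begin{equation}\label{eq_Y}
h_t(Yv,v)=\int_X\big\langle[e^tb\wedge\cdot\,,\Lambda]\alpha,\alpha\big\rangle_{\omega_t}
\,\frac{\omega_t^k}{k!}.
\end{equation}
At a given point, choose coordinates such that
$\omega_t=i\sum dz_j\wedge d\overline z_j$ and
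$e^tb=i\sum\lambda_j\,dz_j\wedge d\overline z_j$. By
\cite[Ch.~VI, \S5]{Demailly}, the commutator in \eqref{eq_Y} multiplies
$dz_I\wedge d\overline z_J$ by the real number
$$y_{IJ}:=\sum_{j\in I}\lambda_j+\sum_{j\in J}\lambda_j-\sum_{j=1}^k\lambda_j.$$
So $Y$ is self-adjoint. The forms $dz_I\wedge d\overline z_J$ are orthogonal
for every $\omega_s$, and the logarithmic derivative of
$|dz_I\wedge d\overline z_J|^2_{\omega_s}\omega_s^k$ at $s=t$ is $-y_{IJ}$.
Therefore, the function $s\mapsto\int|\alpha|^2_{\omega_s}\omega_s^k/k!$ has
derivative $-h_t(Yv,v)$ at $s=t$. This function is at least $h_s(v,v)$, with
equality at $s=t$, so the two have the same derivative there. We conclude by
polarization.
\end{proof}

The computation below is modelled on the differential equations in Schmid's
${\rm SL}_2$-orbit theorem \cite{Schmid}, and on Kronheimer's treatment of
Nahm's equations as a gradient flow with $\mathfrak{sl}_2$-triples as
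critical points \cite{Kronheimer}. No result from these papers is needed.

\begin{lemma}\label{lemma_energy}
The integral $\int_\R(\|Z\|^2+\|W\|^2)\,dt$ is bounded by a constant
depending only on $X$.
\end{lemma}

\begin{proof}
If $M$ is an operator depending on $t$, differentiating
$h_t(Mv,w)=h_t(v,M^*w)$ gives $(M^*)'=(M')^*+[Y,M^*]$. Since $[B,L]=0$, the
Jacobi identity gives $[Y,L]=[H,B]=2B$. It follows that $W=[Y,A]$ and
$[Y,\Lambda]=-2B^*$. Hence
$$\Lambda'=B^*+[Y,\Lambda]=-B^*\quad\mbox{and}\quad (A^*)'=[Y,A^*]=-W^*,$$
and therefore
$$Y'=Y-[B,B^*]=Z\quad\mbox{and}\quad Z'=Z-[B,W^*].$$
Next, $\tr(BW^*)=\tr(B[A^*,Y])=\tr([B,A^*]Y)=\tr(YZ)$, so that
$$\tr(Y[B,W^*])=\tr([Y,B]W^*)=\tr((2B-W)W^*)=2\tr(YZ)-\|W\|^2.$$
As $Z$ is self-adjoint, we obtain
$$\Big(\tr(YZ)+\frac12\tr(Y^2)\Big)'=\|Z\|^2+2\tr(YZ)-\tr(Y[B,W^*])=\|Z\|^2+\|W\|^2.$$
The function differentiated on the left is bounded in terms of $X$ only.
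\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop_gram}]
Let $y_1\geq y_2$ be the two largest eigenvalues of $Y$ on $H^{q,q}(X,\C)$,
counted with multiplicity. We claim that
\begin{equation}\label{eq_weights}
y_1+y_2\leq 2q-1+\eta+c\,(\|Z\|^2+\|W\|^2)
\end{equation}
with $c$ depending only on $X$ and $\eta$. Using orthonormal bases, identify
$(\mathbf H,h_t)$ with a fixed graded Hermitian space. Then $(B,Y)$ belongs
to the compact set $\mathcal K$ of all pairs of operators, with norms
bounded by a fixed constant, such that $B$ raises the index $q$ by one and
$Y$ is self-adjoint and preserves the grading. We regard $y_1,y_2$,
$Z=Y-[B,B^*]$ and $W=2B-[Y,B]$ as continuous functions on $\mathcal K$.

Consider a point of $\mathcal K$ where $Z=W=0$. By the representation theory
of $\mathfrak{sl}_2$, the eigenvalues of $Y$ are integers, and $(B^*)^m$ is
injective on $\ker(Y-m)$ for $m\geq 0$. This operator sends $H^{q,q}$ to
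$H^{q-m,q-m}$, which is zero for $m>q$ and is a line for $m=q$. So
$y_1\leq q$ and $y_2\leq q-1$ at such a point. It follows that
$\|Z\|^2+\|W\|^2$ has a positive lower bound on the compact subset of
$\mathcal K$ where $y_1+y_2\geq 2q-1+\eta$. Since $y_1+y_2$ is bounded on
$\mathcal K$, we get \eqref{eq_weights}.

Let $e_1,e_2$ be an $h_t$-orthonormal basis of the plane spanned by
$v_1,v_2$. By Lemma \ref{lemma_variation},
$$-(\log G)'(t)=h_t(Ye_1,e_1)+h_t(Ye_2,e_2)\leq y_1+y_2.$$
It remains to integrate, using \eqref{eq_weights} and Lemma
\ref{lemma_energy}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th_spectrum}]
We may assume that $\dim H^{q,q}(X,\C)\geq 2$. Take $a:=\omega$ and
$b:=(f^n)^*\omega$. The numbers $D_j:=\int b^j\wedge a^{k-j}$ are
log-concave in $j$ \cite{Gromov}, and $D_j^{1/n}\to d_j$ as $n\to\infty$.
Define $s\leq t$ by
$$e^s:=D_{q-1}/D_q\quad\mbox{and}\quad e^t:=D_q/D_{q+1}.$$
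Both sequences $e^{js}D_j$ and $e^{jt}D_j$ are maximal at $j=q$. Hence
$\int\omega_s^k\lesssim e^{qs}D_q$ and $\int\omega_t^k\lesssim e^{qt}D_q$.

Fix a Hermitian norm $\|\ \|$ on $H^{q,q}(X,\C)$, independent of $n$. A
class $v$ contains a $(q,q)$-form $\alpha$ with
$|\alpha|_\omega\lesssim\|v\|$. Since $\omega_t\geq e^tb$, we have
$|(f^n)^*\alpha|_{\omega_t}\lesssim e^{-qt}\|v\|$. Thus
\begin{equation}\label{eq_upper}
h_t\big((f^n)^*v,(f^n)^*v\big)\lesssim e^{-qt}D_q\|v\|^2.
\end{equation}
By Poincar\'e duality, $\|v\|\lesssim\sup|v\smile\{\gamma\}|$, where
$\gamma$ runs over the closed $(k-q,k-q)$-forms with $|\gamma|_\omega\leq1$.
As $\omega_s\geq\omega$, these forms satisfy $|\gamma|_{\omega_s}\leq 1$.
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq_lower}
\|v\|^2\lesssim e^{qs}D_q\,h_s(v,v).
\end{equation}

We bound the Gram determinant of $(f^n)^*v_1,(f^n)^*v_2$ for $\|\ \|$ using
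successively \eqref{eq_lower}, Proposition \ref{prop_gram} and
\eqref{eq_upper}. For the operator induced on $\bigwedge^2H^{q,q}(X,\C)$,
this gives
$$\Big\|{\textstyle\bigwedge^2}(f^n)^*\Big\|^2
\lesssim(e^{qs}D_q)^2\,e^{(2q-1+\eta)(t-s)}\,(e^{-qt}D_q)^2
=D_q^4\Big(\frac{D_{q-1}D_{q+1}}{D_q^2}\Big)^{1-\eta}.$$
Take the $2n$-th root, let $n\to\infty$ and then $\eta\to0$. The spectral
radius of $\bigwedge^2f^*$ is at most $d_q\sqrt{d_{q-1}d_{q+1}}$. Since
$f^*$ preserves the cone of classes of positive closed currents, $d_q$ is an
eigenvalue, by the Perron--Frobenius theorem. Its product with any other
member of the list of eigenvalues is an eigenvalue of $\bigwedge^2f^*$. This
proves the theorem.
\end{proof}

\section{Domination of forms}\label{section_domination}

We need a norm on smooth forms, closed or not, whose growth under iteration
is controlled by cohomology. It combines the $\ast$-norm of \cite{DS10} with
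the Cauchy--Schwarz argument by which Dinh bounded the spectral radius on
$H^{r,s}$ by $\sqrt{d_rd_s}$ \cite{DinhJGA}.

Let $(M,\omega_M)$ be a compact K\"ahler manifold of dimension $m$ and
$\Phi$ a smooth $(r,s)$-form on $M$. Let $S,S'$ be smooth closed forms of
bidegrees $(r,r)$ and $(s,s)$. We say that $(S,S')$ {\it dominates} $\Phi$
if, at each point, there are finitely many $(r,0)$-covectors $\xi_j$ and
$(s,0)$-covectors $\zeta_j$, possibly zero, such that
\begin{equation}\label{eq_domination}
\Phi=\sum\xi_j\wedge\overline\zeta_j,\qquad
S=\sum i^{r^2}\xi_j\wedge\overline\xi_j,\qquad
S'=\sum i^{s^2}\zeta_j\wedge\overline\zeta_j.
\end{equation}
Equivalently, the Hermitian matrix whose diagonal blocks are the
coefficients of $i^{-r^2}S$ and $i^{-s^2}S'$, and whose upper right block is
given by the coefficients of $\Phi$, is positive semi-definite. So the
triples \eqref{eq_domination} form a closed convex cone. The forms $S,S'$
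are positive. The mass $\|S\|:=\int S\wedge\omega_M^{m-r}$ is therefore
comparable with the norm of the class $\{S\}$, and similarly for $S'$.
Define
$$\|\Phi\|_\ast:=\inf\big\{\|S\|^{1/2}\|S'\|^{1/2}:\ (S,S')\mbox{ dominates }\Phi\big\}.$$

\begin{lemma}\label{lemma_norm}
This defines a norm, invariant under conjugation, with the following
properties.
\begin{enumerate}
\item[\rm(a)] $\|\Phi\|_{L^1}\lesssim\|\Phi\|_\ast\lesssim\|\Phi\|_\infty$.
\item[\rm(b)] $\|\Phi\wedge\Psi\|_\ast\lesssim\|\Phi\|_\ast\|\Psi\|_\ast$.
In particular, $|\int\Phi\wedge\Psi|\lesssim\|\Phi\|_\ast\|\Psi\|_\ast$ for
complementary bidegrees.
\item[\rm(c)] Let $\tau:M'\to M$ be a holomorphic map between compact
K\"ahler manifolds and let $\nu_q$ be the norm of $\tau^*$ on $H^{q,q}$.
Then $\|\tau^*\Phi\|_\ast\lesssim\sqrt{\nu_r\nu_s}\,\|\Phi\|_\ast$, with a
constant independent of $\tau$.
\item[\rm(d)] If $\tau:M\to M'$ is a fixed holomorphic submersion onto a
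compact K\"ahler manifold, then $\|\tau_*\Phi\|_\ast\lesssim\|\Phi\|_\ast$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(S,S')$ dominates $\Phi$, then $(|z|^2S,|z'|^2S')$ dominates $zz'\Phi$
for $z,z'\in\C$, and $(S',S)$ dominates $\overline\Phi$. This gives the
homogeneity and the invariance under conjugation. It also shows that
$\|\Phi\|_\ast=\inf\frac12(\|S\|+\|S'\|)$, whence the triangle inequality.
The first inequality in (a) follows from Cauchy--Schwarz. The second holds
because $(c\,\omega_M^r,c\,\omega_M^s)$ dominates $\Phi$ when $c$ is a large
fixed multiple of $\|\Phi\|_\infty$.

If $(R,R')$ dominates $\Psi$, multiplying the expressions
\eqref{eq_domination} shows that $(S\wedge R,S'\wedge R')$ dominates
$\Phi\wedge\Psi$. Clearly, $(\tau^*S,\tau^*S')$ dominates $\tau^*\Phi$.
Since masses are comparable with norms of classes, (b) and (c) follow.

For the same reason, (d) holds if $(\tau_*S,\tau_*S')$ dominates
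$\tau_*\Phi$. Use a partition of unity and coordinates $(x,w)$ with
$\tau(x,w)=x$ and $w=(w_1,\ldots,w_e)$. Put
$dw:=dw_1\wedge\ldots\wedge dw_e$, and let $dw\wedge\xi_j^0$ and
$dw\wedge\zeta_j^0$ be the parts of $\xi_j$ and $\zeta_j$ divisible by $dw$.
Only these parts contribute to the integrals along the fibres. Up to a
constant of modulus one in the first entry, depending only on the degrees,
$(\tau_*\Phi,\tau_*S,\tau_*S')$ is thus obtained by integrating the triples
\eqref{eq_domination} built from $\xi_j^0,\zeta_j^0$ against a positive
measure. So it belongs to the same closed convex cone.
\end{proof}

Let $D$ run over the four operators $\id,\partial,\dbar,\ddbar$. For a real
number $N\geq 1$, put
$$\|\Phi\|_\diamond:=\sum_D\|D\Phi\|_\ast,\qquad
\|\Phi\|_{\ast,N}:=\|\Phi\|_\ast+e^{-N}\|\Phi\|_\infty,\qquad
\|\Phi\|_{\diamond,N}:=\sum_D\|D\Phi\|_{\ast,N}.$$
The last two norms decrease with $N$. Lemma \ref{lemma_norm} and the Leibniz
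rule give
\begin{equation}\label{eq_algebra}
\|\Phi\|_\diamond\lesssim\|\Phi\|_{\Cc^2}\quad\mbox{and}\quad
\|\Phi\wedge\Psi\|_\diamond\lesssim\|\Phi\|_\diamond\|\Psi\|_\diamond.
\end{equation}

The next proposition allows us to solve $\partial$ and $\dbar$ in the
$\ast$-norm with a loss which is only logarithmic in the sup-norm. It plays
the role of the exponential estimate for super-potentials in \cite{DSmix}.

\begin{proposition}\label{prop_homotopy}
There are linear operators $K$, $K'$, $P$ on the smooth forms on $X$, of
bidegrees $(-1,0)$, $(0,-1)$, $(0,0)$, such that
\begin{equation}\label{eq_homotopy}
\partial K+K\partial=\dbar K'+K'\dbar=\id-P,\qquad
\dbar K+K\dbar=\partial K'+K'\partial=0.
\end{equation}
The operator $P$ takes values in the harmonic forms, and it satisfies
$P\partial=P\dbar=0$ and $\|P\Phi\|_\infty\lesssim\|\Phi\|_\ast$. Moreover,
uniformly in $N\geq1$,
\begin{equation}\label{eq_tame}
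\|K\Phi\|_{\ast,N}\lesssim N\|\Phi\|_{\ast,N}\quad\mbox{and}\quad
\|K\Phi\|_{\diamond,N}\lesssim N\|\Phi\|_{\diamond,N},
\end{equation}
and the same estimates hold for $K'$.
\end{proposition}

\begin{proof}
We first recall the kernel used in \cite{BGS,DS05}. Let
$\pi:\widehat X\to X\times X$ be the blow-up of the diagonal $\Delta$ and
$\widehat\Delta$ the exceptional divisor. The manifold $\widehat X$ carries
a K\"ahler form $\widehat\omega$. The two projections
$\pi_1,\pi_2:\widehat X\to X$ are submersions, and so are their restrictions
to $\widehat\Delta$. By the K\"unneth formula, the class $\{\Delta\}$
contains a $(k,k)$-form $\alpha_\Delta=\sum\alpha_j(x)\wedge\alpha_j'(y)$,
with $\alpha_j,\alpha_j'$ harmonic and of pure bidegree.

The class $\pi^*\{\Delta\}$ vanishes outside $\widehat\Delta$, so it lies in
the image of the Gysin map of $\widehat\Delta$. The ring
$H^*(\widehat\Delta)$ is generated by the restrictions of $\pi_1^*H^*(X)$
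and of $\{\widehat\Delta\}$, so every class on $\widehat\Delta$ extends to
$\widehat X$. Hence there is a smooth closed $(k-1,k-1)$-form $\gamma$ on
$\widehat X$ with $\pi^*\{\Delta\}=\{\widehat\Delta\}\smile\{\gamma\}$. The
current $\pi_*([\widehat\Delta]\wedge\gamma)$ is a multiple of $[\Delta]$
and has class $\{\Delta\}$, so it is equal to $[\Delta]$.

Let $\varsigma$ be the canonical section of the line bundle of
$\widehat\Delta$. Choose a Hermitian metric with $|\varsigma|\leq1$ and put
$u:=\log|\varsigma|^2$. The current $[\widehat\Delta]-\frac i{2\pi}\ddbar u$
is a smooth closed form. By the $\ddbar$-lemma, there is a smooth
$(k-1,k-1)$-form $\gamma'$ such that
$$\ddbar U=[\widehat\Delta]\wedge\gamma-\pi^*\alpha_\Delta,
\quad\mbox{where}\quad U:=\frac i{2\pi}u\gamma+\gamma'.$$
For a current $Q$ on $\widehat X$, write
$\Op(Q)\Phi:=(\pi_1)_*(Q\wedge\pi_2^*\Phi)$. We have
$\partial\Op(Q)=\Op(\partial Q)+(-1)^{\deg Q}\Op(Q)\partial$, and likewise
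for $\dbar$. Since $\Op([\widehat\Delta]\wedge\gamma)=\id$, the operators
$$K:=\Op(\dbar U),\qquad K':=-\Op(\partial U),\qquad P:=\Op(\pi^*\alpha_\Delta)$$
satisfy \eqref{eq_homotopy}. The form $P\Phi$ is a combination of the
$\alpha_j$ with coefficients $\int\alpha_j'\wedge\Phi$. This gives the
properties of $P$.

Near a point of $\widehat\Delta$, there are coordinates $(x,w)$ with
$\pi_1=x$ and $\widehat\Delta=\{w_1=0\}$. In them, $u-\log|w_1|^2$ is
smooth. So the singularities of $\dbar U$ and $\partial U$ are integrable on
the fibres of $\pi_1$ and do not move with $x$. It follows that $K$ and $K'$
preserve smoothness and are bounded for the sup-norm.

We now prove \eqref{eq_tame} for $K$; the proof for $K'$ is the same.
Consider the smooth function $v:=\log(1+e^{2N}|\varsigma|^2)$. We have
$0\leq v\leq 3N$. Since $v$ is a convex function of $u$ with slope between
$0$ and $1$, we have $i\ddbar v\geq-c\,\widehat\omega$ with $c$ independent
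of $N$. Therefore,
$$i\partial v\wedge\dbar v=\tfrac12\,i\ddbar(v^2)-v\,i\ddbar v
\leq S:=\tfrac12\,i\ddbar(v^2)+3cN\widehat\omega.$$
So $(1,S)$ dominates $\dbar v$, and $\|\dbar v\|_\ast\lesssim N^{1/2}$. Write
$\dbar U=Q_1+Q_2$ with
$$Q_1:=\frac i{2\pi}\dbar v\wedge\gamma+\dbar\gamma',\qquad
Q_2:=\frac i{2\pi}\,\frac{\dbar u\wedge\gamma}{1+e^{2N}|\varsigma|^2}.$$
Lemma \ref{lemma_norm} gives
$\|\Op(Q_1)\Phi\|_\ast\lesssim N^{1/2}\|\Phi\|_\ast$. The $L^1$-norm of the
coefficients of $Q_2$ on each fibre of $\pi_1$ is bounded by a constant times
$\int_0^\infty(1+e^{2N}r^2)^{-1}dr\lesssim e^{-N}$. Hence
$\|\Op(Q_2)\Phi\|_\infty\lesssim e^{-N}\|\Phi\|_\infty$. With Lemma
\ref{lemma_norm}(a), this proves the first estimate in \eqref{eq_tame}. The
second one follows from it, because \eqref{eq_homotopy} gives
$$\partial K\Phi=\Phi-P\Phi-K\partial\Phi,\qquad
\dbar K\Phi=-K\dbar\Phi,\qquad
\ddbar K\Phi=K\ddbar\Phi-\dbar\Phi.\qedhere$$
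\end{proof}

\section{Speed of convergence to Green currents}\label{section_green}

From now on, $f$ has a dominant degree $d:=d_p$, and we write $F:=f^*$.
Since $\sqrt{d_{p-1}d_{p+1}}<d$, Theorem \ref{th_spectrum} shows that $f$
has simple action on cohomology. We can therefore use the following results
of \cite{DS10}, see also \cite[Sections 3 and 4]{DSmix}.

There are positive closed currents $T_+$ and $T_-$ of bidegrees $(p,p)$ and
$(k-p,k-p)$, the {\it Green currents}, such that $f^*T_+=d\,T_+$,
$f_*T_-=d\,T_-$ and $\{T_+\}\smile\{T_-\}=1$. For every smooth closed
$(p,p)$-form $\alpha$, the forms $d^{-n}F^n\alpha$ converge to
$\langle T_-,\alpha\rangle T_+$, and the symmetric statement holds for
$f^{-1}$. In particular,
$$S_m^+:=\frac{d^{-m}F^m\omega^p}{\langle T_-,\omega^p\rangle}\to T_+
\quad\mbox{and}\quad
S_m^-:=\frac{d^{-m}F^{-m}\omega^{k-p}}{\langle T_+,\omega^{k-p}\rangle}\to T_-.$$
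The current $T_+$ has a continuous super-potential, so that its
wedge-product with a positive closed current is defined and depends
continuously on that current. The equilibrium measure is the invariant
probability measure $\mu:=T_+\wedge T_-=\lim T_+\wedge S_m^-$.

Let $H'\subset H^{p,p}(X,\C)$ be the invariant hyperplane of classes
orthogonal to $\{T_-\}$. Fix constants $\delta_+,\delta_-\in[1,d)$ such
that, with $\delta:=\max(\delta_+,\delta_-)$,
\begin{equation}\label{eq_delta}
\|F^n\|\lesssim\delta_\pm^n\ \mbox{ on } H^{p\pm1,p\pm1}(X,\C)
\quad\mbox{and}\quad\|F^n\|\lesssim\delta^n\ \mbox{ on } H',
\end{equation}
where the signs are taken equal. By Theorem \ref{th_spectrum}, any choice
with $d_{p\pm1}<\delta_\pm<d$ works. By Poincar\'e duality, $f^{-1}$
satisfies the same conditions with $k-p$, $T_\mp$, $\delta_\mp$ in place of
$p$, $T_\pm$, $\delta_\pm$.

On every $H^{q,q}(X,\C)$, the norm of $F^{\pm n}$ is $O(d^n)$. So Lemma
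\ref{lemma_norm}(c) gives, in every bidegree,
\begin{equation}\label{eq_bounded}
\|d^{-n}F^{\pm n}\Phi\|_\diamond\lesssim\|\Phi\|_\diamond\quad\mbox{for } n\geq0.
\end{equation}
In particular, $\|S_m^\pm\|_\diamond\lesssim1$, and hence
$|\langle T_\pm,\Phi\rangle|\lesssim\|\Phi\|_\ast$. Fix $\ell\geq1$ such
that $\|F^{\pm1}\Phi\|_\infty\leq e^\ell\|\Phi\|_\infty$ for all forms. If
$\Phi$ has bidegree $(r,s)$ with $r,s\in\{p-1,p+1\}$, Lemma
\ref{lemma_norm}(c) gives the better bounds
\begin{equation}\label{eq_slow}
\|F^j\Phi\|_\ast\lesssim\delta^j\|\Phi\|_\ast\quad\mbox{and}\quad
\|F^j\Phi\|_{\ast,N+\ell j}\lesssim\delta^j\|\Phi\|_{\ast,N}\quad\mbox{for } j\geq0.
\end{equation}

The aim of this section is the following estimate, in which neither form is
assumed to be closed.

\begin{proposition}\label{prop_green}
Let $\Phi$ and $\Psi$ be smooth forms of bidegrees $(p,p)$ and $(k-p,k-p)$.
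For all $n\geq0$ and $N\geq1$, we have
$$\Big|\int_XF^n\Phi\wedge\Psi-d^n\langle T_-,\Phi\rangle\langle T_+,\Psi\rangle\Big|
\leq C\,(N+n)^8\,\delta^n\,\|\Phi\|_{\diamond,N}\|\Psi\|_\diamond,$$
where $C$ is independent of $\Phi,\Psi,n$ and $N$.
\end{proposition}

Fix $\Psi$ with $\|\Psi\|_\diamond\leq1$ and denote by $E_n(\Phi)$ the
expression inside the absolute value. It is linear in $\Phi$, and the
invariance of $T_-$ gives $E_n(F^j\Phi)=E_{n+j}(\Phi)$. We write
$N_j:=N+\ell j$; for $j\leq n$, we have $N_j\lesssim N+n$. We begin with two
particular cases.

\begin{lemma}\label{lemma_exact}
If $\sigma$ is a smooth $(p-1,p)$-form, then
$$|E_n(\partial\sigma)|\lesssim(N+n)^3\delta^n\|\sigma\|_{\diamond,N}.$$
The same bound holds for $E_n(\dbar\sigma)$ if $\sigma$ has bidegree
$(p,p-1)$.
\end{lemma}

\begin{proof}
The second assertion follows from the first by conjugation. Assume that
$\|\sigma\|_{\diamond,N}\leq1$. For $0\leq j\leq n$, put
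$\sigma_j:=K'F^j\dbar\sigma$. The form $F^j\dbar\sigma$ is $\dbar$-exact, so
\eqref{eq_homotopy} gives $\dbar\sigma_j=F^j\dbar\sigma$. Hence the forms
$$\rho_0:=\sigma-\sigma_0\quad\mbox{and}\quad
\rho_j:=F\sigma_{j-1}-\sigma_j\quad(1\leq j\leq n)$$
are $\dbar$-closed. Thus $\rho_j=P\rho_j+\dbar K'\rho_j$ and
$\partial\rho_j=\ddbar K'\rho_j$. Applying $\partial$ to the identity
$F^n\sigma=\sigma_n+\sum_{j=0}^nF^{n-j}\rho_j$, we get
\begin{equation}\label{eq_telescope}
F^n\partial\sigma=\partial\sigma_n+\sum_{j=0}^n\ddbar F^{n-j}K'\rho_j.
\end{equation}
Since $\dbar\sigma$ has bidegree $(p-1,p+1)$, we deduce from \eqref{eq_slow}
and \eqref{eq_tame} that
$$\|\sigma_j\|_{\ast,N_j}+\|\rho_j\|_{\ast,N_j}\lesssim(N+n)\delta^j
\quad\mbox{and}\quad\|K'\rho_j\|_\ast\lesssim(N+n)^2\delta^j.$$
The form $K'\rho_j$ has bidegree $(p-1,p-1)$, so \eqref{eq_slow} applies
again and gives $\|F^{n-j}K'\rho_j\|_\ast\lesssim(N+n)^2\delta^n$. Finally,
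$\langle T_-,\partial\sigma\rangle=0$ because $T_-$ is closed. By
\eqref{eq_telescope}, Stokes' formula and Lemma \ref{lemma_norm}(b),
$$|E_n(\partial\sigma)|\lesssim\|\sigma_n\|_\ast\|\partial\Psi\|_\ast
+\sum_{j=0}^n\|F^{n-j}K'\rho_j\|_\ast\|\ddbar\Psi\|_\ast
\lesssim(N+n)^3\delta^n.\qedhere$$
\end{proof}

\begin{lemma}\label{lemma_ddc_closed}
If $\Theta$ is a smooth $(p,p)$-form with $\ddbar\Theta=0$, then
$$|E_n(\Theta)|\lesssim(N+n)^5\delta^n\|\Theta\|_{\diamond,N}.$$
\end{lemma}

\begin{proof}
Consider first a harmonic $(p,p)$-form $\alpha$, and let $\alpha_j$ be the
harmonic form cohomologous to $F^j\alpha$. By the $\ddbar$-lemma, there is a
linear map $V$, from the finite-dimensional space of harmonic $(p,p)$-forms
to the smooth $(p-1,p-1)$-forms, such that $F\alpha=\alpha_1+\ddbar V\alpha$.
By induction,
$$F^n\alpha=\alpha_n+\sum_{j=0}^{n-1}\ddbar F^jV\alpha_{n-1-j}.$$
If $\{\alpha\}\in H'$, then $\langle T_-,\alpha\rangle=0$ and
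$\|\alpha_j\|_\infty\lesssim\delta^j\|\alpha\|_\infty$. Stokes' formula and
\eqref{eq_slow} give
\begin{equation}\label{eq_harmonic}
|E_n(\alpha)|\lesssim(n+1)\delta^n\|\alpha\|_\infty.
\end{equation}
If $\{\alpha\}=\{T_+\}$, then $\alpha_j=d^j\alpha$,
$\langle T_-,\alpha\rangle=1$ and $d^{-n}F^n\alpha\to T_+$. Hence
$$|E_n(\alpha)|=d^n\Big|\sum_{j\geq n}d^{-j-1}\int_XF^jV\alpha\wedge\ddbar\Psi\Big|
\lesssim\delta^n.$$
By linearity, \eqref{eq_harmonic} holds for every harmonic $(p,p)$-form.

Now write $\Theta=P\Theta+\partial K\Theta+K\partial\Theta$. We have
$\dbar K\partial\Theta=K\ddbar\Theta=0$. Using \eqref{eq_homotopy} once
more, we obtain
$$\Theta=P(\Theta+K\partial\Theta)+\partial(K\Theta)+\dbar(K'K\partial\Theta).$$
By \eqref{eq_tame}, the three forms in parentheses have
$\|\ \|_{\diamond,N}$-norm $\lesssim N^2\|\Theta\|_{\diamond,N}$. We apply
\eqref{eq_harmonic} to the first term and Lemma \ref{lemma_exact} to the
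other two.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop_green}]
If $R$ is a $\ddbar$-exact form, then $KR$ is $\dbar$-closed by
\eqref{eq_homotopy}, and therefore
$$\ddbar K'KR=\partial(KR-PKR)=\partial KR=R.$$
Assume that $\|\Phi\|_{\diamond,N}\leq1$ and put $R:=\ddbar\Phi$ and
$\Phi_j:=K'KF^jR$. Then $\ddbar\Phi_j=F^jR$. So the forms
$$\Theta_0:=\Phi-\Phi_0\quad\mbox{and}\quad
\Theta_j:=F\Phi_{j-1}-\Phi_j\quad(1\leq j\leq n)$$
are $\ddbar$-closed. Since $R$ is closed and of bidegree $(p+1,p+1)$,
\eqref{eq_slow} gives
$\|F^jR\|_{\diamond,N_j}=\|F^jR\|_{\ast,N_j}\lesssim\delta^j$. By
\eqref{eq_tame},
$$\|\Phi_j\|_{\diamond,N_j}+\|\Theta_j\|_{\diamond,N_j}\lesssim(N+n)^2\delta^j.$$
The identity $F^n\Phi=\Phi_n+\sum_{j=0}^nF^{n-j}\Theta_j$ gives
$$E_n(\Phi)=E_0(\Phi_n)+\sum_{j=0}^nE_{n-j}(\Theta_j).$$
We have $|E_0(\Phi_n)|\lesssim\|\Phi_n\|_\ast\lesssim(N+n)^2\delta^n$. Lemma
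\ref{lemma_ddc_closed}, used with $N_j$ and $n-j$, bounds each of the $n+1$
other terms by a constant times $(N+n)^7\delta^n$.
\end{proof}

\section{Decay of correlations}\label{section_mixing}

We keep the notation of Section \ref{section_green} and put
$\theta_\pm:=\delta_\pm/d$ and $\theta:=\delta/d$. Theorems \ref{th_main}
and \ref{th_multiple} will both be deduced from the next proposition. Its
point is that the $\Cc^2$-norms enter only through their logarithms.

\begin{proposition}\label{prop_correlation}
Let $M\geq1$ and let $\varphi,\psi$ be smooth functions with $\Cc^2$-norms
at most $e^M$. Assume that $\|\varphi S_m^+\|_\diamond\leq1$ and
$\|\psi S_m^-\|_\diamond\leq1$ for all integers $m\geq M$. Then
$$|I_n(\varphi,\psi)|\leq C\,M^8\theta^n\quad\mbox{for } 0\leq n\leq M,$$
where $C$ is independent of $\varphi,\psi,n$ and $M$.
\end{proposition}

We need to know how fast $\mu$ is approximated.

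\begin{lemma}\label{lemma_approx}
For every smooth function $g$ and every $m\geq1$, we have
$$\big|\langle T_-,gS_m^+\rangle-\langle\mu,g\rangle\big|
+\Big|\int_Xg\,S_m^+\wedge S_m^--\langle\mu,g\rangle\Big|
\lesssim m^8\theta^m\|g\|_\diamond.$$
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop_green} with $N=1$, $\Phi=S_0^+$ and
$\Psi=gS_l^-$. Using \eqref{eq_algebra}, we get, uniformly in $l$,
$$\Big|\int_Xg\,S_m^+\wedge S_l^--\langle T_+\wedge S_l^-,g\rangle\Big|
\lesssim m^8\theta^m\|g\|_\diamond.$$
Letting $l\to\infty$ gives the bound for the first term. The same
proposition for $f^{-1}$, with $\Phi=S_0^-$ and $\Psi=gS_m^+$, shows that
$\int g\,S_m^+\wedge S_m^-$ differs from $\langle T_-,gS_m^+\rangle$ by
$O(m^8\theta^m\|g\|_\diamond)$. The bound for the second term follows.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop_correlation}]
By the chain rule, the quantities $\|(\varphi\circ f^n)\psi\|_\diamond$ and
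$\|\varphi\|_\diamond\|\psi\|_\infty$ are $O(e^{cM})$, for a constant $c$
depending only on $f$. Fix $c'\geq1$ with $\theta^{c'}e^c\leq\theta$, and
put $m:=\lceil c'M\rceil$ and $N:=M+\ell m$. Since $S_m^+$ is closed and
$\|S_m^+\|_\infty\lesssim e^{\ell m}$, the form $\Phi:=\varphi S_m^+$
satisfies $\|\Phi\|_{\diamond,N}\lesssim1$. We also have
$d^{-n}F^n\Phi=(\varphi\circ f^n)S^+_{m+n}$. Apply Proposition
\ref{prop_green} with $\Psi:=\psi S_l^-$ and let $l\to\infty$. This gives
$$\big|\langle T_-,(\varphi\circ f^n)\psi\,S_{m+n}^+\rangle
-\langle T_-,\varphi S_m^+\rangle\langle\mu,\psi\rangle\big|\lesssim M^8\theta^n.$$
By Lemma \ref{lemma_approx}, the difference inside the absolute value is
equal to $I_n(\varphi,\psi)$ up to an error
$O(M^8\theta^me^{cM})$. Our choice of $m$ gives
$\theta^me^{cM}\leq\theta^M\leq\theta^n$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th_main} and Corollary \ref{cor_surface}]
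We have already seen that $f$ has simple action. Put
$\vartheta_0:=\max(\theta_+^{\beta/2},\theta_-^{\beta'/2})$, so that
$\theta\leq\vartheta_0<1$. We show that
\begin{equation}\label{eq_final}
|I_n(\varphi,\psi)|\lesssim(n+1)^{10}\vartheta_0^n
\quad\mbox{if}\quad\|\varphi\|_{\Cc^\beta}\leq1,\ \|\psi\|_{\Cc^{\beta'}}\leq1.
\end{equation}

A partition of unity and convolutions with an even kernel provide, for
$0<r\leq1$, smooth functions $\varphi^{(r)}$ with
$\|\varphi-\varphi^{(r)}\|_\infty\lesssim r^\beta$ and
$\|\varphi^{(r)}\|_{\Cc^2}\lesssim r^{\beta-2}$. For integers $a\geq0$, put
$r_a:=\theta_+^{a/2}$. Define $\varphi_0:=\varphi^{(1)}$ and
$\varphi_a:=\varphi^{(r_a)}-\varphi^{(r_{a-1})}$ for $a\geq1$. Then
$$\varphi=\sum_{a\geq0}\varphi_a\quad\mbox{and}\quad
\|\varphi_a\|_{\Cc^j}\lesssim r_a^{\beta-j}\quad\mbox{for } j=0,1,2,$$
the case $j=1$ following from the two others by interpolation. By Lemma
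\ref{lemma_norm}(c), the norm of $d^{-a}F^a$ for $\|\ \|_\ast$ is $O(1)$ in
bidegree $(p,p)$, $O(r_a)$ in bidegrees $(p+1,p)$ and $(p,p+1)$, and
$O(r_a^2)$ in bidegree $(p+1,p+1)$. So for $m\geq a$,
$$\|(\varphi_a\circ f^a)S_m^+\|_\diamond
=\|d^{-a}F^a(\varphi_aS_{m-a}^+)\|_\diamond
\lesssim\sum_{j=0}^2r_a^j\|\varphi_a\|_{\Cc^j}\lesssim\vartheta_0^a.$$
In the same way, with $f^{-1}$ and the scales $\theta_-^{b/2}$, we write
$\psi=\sum_{b\geq0}\psi_b$, where $\|\psi_b\|_\infty\lesssim\vartheta_0^b$
and $\|(\psi_b\circ f^{-b})S_m^-\|_\diamond\lesssim\vartheta_0^b$ for
$m\geq b$.

Suppose that $a+b\leq n$. The $\Cc^2$-norms of
$\vartheta_0^{-a}\varphi_a\circ f^a$ and
$\vartheta_0^{-b}\psi_b\circ f^{-b}$ are at most exponential in $n$. After
division by a constant, these functions satisfy the hypotheses of
Proposition \ref{prop_correlation}, with $M$ a fixed multiple of $n+1$.
Since $\mu$ is invariant,
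$$|I_n(\varphi_a,\psi_b)|=|I_{n-a-b}(\varphi_a\circ f^a,\psi_b\circ f^{-b})|
\lesssim(n+1)^8\vartheta_0^{a+b}\theta^{n-a-b}\leq(n+1)^8\vartheta_0^n.$$
For $a+b>n$, we only use
$|I_n(\varphi_a,\psi_b)|\leq2\|\varphi_a\|_\infty\|\psi_b\|_\infty
\lesssim\vartheta_0^{a+b}$. Summing over $a$ and $b$ gives \eqref{eq_final}.

If $\delta_\pm$ are close enough to $d_{p\pm1}$, then
$\vartheta_0<\vartheta$, and Theorem \ref{th_main} follows. On a surface, we
have $p=1$ and $d=e^h$. The hyperplane $H'$ is the sum of the line of
$\{T_-\}$, on which $F=1/d$, and of the orthogonal complement of
$\{T_+\},\{T_-\}$. On this complement, the invariant intersection form is
negative definite by the Hodge index theorem. So \eqref{eq_delta} holds with
$\delta_\pm=1$, and \eqref{eq_final} is Corollary \ref{cor_surface}.
\end{proof}

We turn to d.s.h.\ observables. Let $\mathcal Q$ be the set of quasi-p.s.h.\
functions $u$ with $i\ddbar u\geq-\omega$ and $\int|u|\,\omega^k\leq1$. Up
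to equivalence of norms, $\|\varphi\|_{\DSH}$ is the infimum of the $c>0$
such that $\varphi=c(u-u')$ with $u,u'\in\mathcal Q$.

\begin{lemma}\label{lemma_dsh}
Let $1\leq q<\infty$. There is $\epsilon>0$ such that every
$u\in\mathcal Q$ admits smooth approximations $u_N$, $N=1,2,\ldots$, with
$$\|u_N\|_\diamond\lesssim N,\qquad\|u_N\|_{\Cc^2}\lesssim e^{(2k+2)N},\qquad
\|u-u_N\|_{L^q(\mu)}\lesssim e^{-\epsilon N},$$
uniformly in $u$. In particular, $\mathcal Q$ is bounded in $L^q(\mu)$.
\end{lemma}

\begin{proof}
Let $B_r$ be the ball of centre $0$ and radius $r$ in $\C^k$. Using a
partition of unity and local potentials of $\omega$, we write $u$ as a fixed
smooth function plus finitely many terms $\chi v$. Here $v$ is p.s.h.\ with
bounded $L^1$-norm on a chart identified with $B_5$, and $\chi\geq0$ is a
fixed smooth function with compact support in $B_1$. It is enough to
approximate $\chi v$.

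We first check that every smooth bounded p.s.h.\ function $w$ on $B_3$
satisfies
\begin{equation}\label{eq_psh}
\|\chi w\|_\diamond\lesssim\|w\|_{L^\infty(B_3)}.
\end{equation}
We can assume that $0\leq w\leq1$. A regularized maximum of $w+w^2$ and
$3|z|^2-5$ is a smooth p.s.h.\ function equal to the former on $B_1$ and to
the latter outside $B_2$. Multiply it by a fixed cut-off function, supported
in $B_3$ and equal to $1$ on $B_2$. We get a smooth function $\widetilde w$
on $X$ such that $S:=i\ddbar\widetilde w+c\,\omega$ is positive, for a fixed
constant $c$. The form $S$ is closed, has bounded mass, and is at least
$i\ddbar w+i\partial w\wedge\dbar w$ on $B_1$. So the products of
$\partial w$, $\dbar w$, $\ddbar w$ with a cut-off function supported in
$B_1$ are dominated by $(S,1)$, $(1,S)$, $(S,S)$ respectively. The Leibniz
rule and Lemma \ref{lemma_norm} give \eqref{eq_psh}.

For $N\geq0$, let $v_N$ be the convolution of $v$ with a standard radial
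kernel $\varrho_N$ of radius $e^{-N}$. On $B_3$, these functions are smooth
and p.s.h., have $\Cc^2$-norm $O(e^{(2k+2)N})$, and decrease to $v$ at every
point. Spherical means of a p.s.h.\ function are convex in the logarithm of
the radius. Hence $v_0\geq v_N\geq v_0-N(v_0-v_1)$ for $N\geq1$. So
$|v_N|\lesssim N$ on $B_3$, and \eqref{eq_psh} gives
$\|\chi v_N\|_\diamond\lesssim N$.

Put $g_N:=\chi(v_N-v_{N+1})$. We have $0\leq g_N\lesssim N$ and, for the
Lebesgue measure,
$$\int g_N\leq\int\chi(v_N-v)=\int v\,(\chi*\varrho_N-\chi)\lesssim e^{-N}.$$
Since $\|S_m^+\wedge S_m^-\|_\infty\lesssim e^{2\ell m}$, Lemma
\ref{lemma_approx} gives
$\langle\mu,g_N\rangle\lesssim Nm^8\theta^m+e^{2\ell m-N}$. With
$m:=\lceil N/(4\ell)\rceil$, this is exponentially small in $N$. As
$0\leq g_N\lesssim N$, the same is true for $\|g_N\|_{L^q(\mu)}$, and hence
for the $L^q(\mu)$-norm of $\chi(v_N-v)=\sum_{j\geq N}g_j$.
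\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th_multiple}]
We may assume that $\theta<\vartheta<1$ and, by multilinearity, that the
$\varphi_j$ belong to $\mathcal Q$. As in \cite{Vergamini}, we cut at the
largest gap $n:=n_{i+1}-n_i$. Define
$$\varphi:=\prod_{j>i}\varphi_j\circ f^{n_j-n_{i+1}}\quad\mbox{and}\quad
\psi:=\prod_{j\leq i}\varphi_j\circ f^{n_j-n_i}.$$
The integral of the whole product is
$\langle\mu,(\varphi\circ f^n)\psi\rangle$. By Lemma \ref{lemma_dsh} and
H\"older's inequality, the integrals of all partial products are bounded. By
induction on $\kappa$, it is therefore enough to prove that
$|I_n(\varphi,\psi)|\lesssim\vartheta^n$ for $n\geq1$.

Replace each $\varphi_j$ with the approximation given by Lemma
\ref{lemma_dsh}, for $q=\kappa+1$ and for $N$ a large fixed multiple of $n$.
By H\"older's inequality and the invariance of $\mu$, this changes
$I_n(\varphi,\psi)$ by $O(\theta^n)$. We keep the same notation, so now
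$\|\varphi_j\|_\diamond\lesssim n$. Since $n_\kappa-n_0\leq\kappa n$, the
$\Cc^2$-norms of $\varphi$ and $\psi$ are at most exponential in $n$.

For $m\geq\kappa n$, the form $\varphi S_m^+$ is obtained from
$S^+_{m-n_\kappa+n_{i+1}}$ by alternately multiplying by one of the
$\varphi_j$ and applying a power of $d^{-1}F$. So \eqref{eq_algebra} and
\eqref{eq_bounded} give $\|\varphi S_m^+\|_\diamond\lesssim n^{\kappa-i}$.
Similarly, $\|\psi S_m^-\|_\diamond\lesssim n^{i+1}$. Proposition
\ref{prop_correlation}, with $M$ a fixed multiple of $n$, yields
$|I_n(\varphi,\psi)|\lesssim n^{\kappa+9}\theta^n\lesssim\vartheta^n$.
\end{proof}

We end with the examples announced in the introduction. Let $E$ be the
elliptic curve $\C/\Z[i]$. By bilinearity, we may use complex-valued
observables.

\begin{remark}\label{rk_tori}
{\it The threshold \eqref{eq_threshold} is optimal for all $k\geq2$ and all
$\beta,\beta'$.} Let $f$ act on $E^k$ by a block diagonal matrix whose
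blocks are companion matrices of $x^2-3x+1$ or $x^3-x-1$. Each block has one
eigenvalue of modulus larger than $1$, and its other eigenvalues have a
common modulus smaller than $1$. Order all the eigenvalues so that
$|\lambda_1|\geq\cdots\geq|\lambda_k|$. Then
$d_q=|\lambda_1\cdots\lambda_q|^2$, and the dominant index $p$ is the number
of blocks. The Green currents have constant coefficients and $\mu$ is the
Haar measure.

Let $e$ and $e'$ be non-trivial characters of the factors of $E^k$
corresponding to the blocks of $\lambda_p$ and $\lambda_{p+1}$. We have
$I_n(e,\overline e\circ f^n)=I_n(e'\circ f^{-n},\overline{e'})=1$, whereas
$$\|e\circ f^n\|_{\Cc^{\beta'}}\lesssim|\lambda_p|^{n\beta'}
=\Big(\frac{d_p}{d_{p-1}}\Big)^{n\beta'/2},\qquad
\|e'\circ f^{-n}\|_{\Cc^\beta}\lesssim|\lambda_{p+1}|^{-n\beta}
=\Big(\frac{d_p}{d_{p+1}}\Big)^{n\beta/2}.$$
So Theorem \ref{th_main} fails for every $\vartheta$ below the threshold. It
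can also fail at the threshold. Take $k=2$, $\lambda:=\lambda_1$ and
$0<\beta=\beta'<1$. The lacunary series
$\varphi:=\sum_{j\geq0}\lambda^{-j\beta}\,e\circ f^{-j}$ and
$\psi:=\sum_{j\geq0}\lambda^{-j\beta}\,\overline e\circ f^j$ define
$\Cc^\beta$ functions, and $I_n(\varphi,\psi)=(n+1)\,d_1^{-n\beta/2}$. Thus
some polynomial factor is necessary in Corollary \ref{cor_surface}. We do
not claim that the degree $10$ is optimal.
\end{remark}

\begin{remark}\label{rk_smooth}
{\it No better exponent holds in general for smooth observables.} Consider
the above map on $E^2$. In suitable linear coordinates near the origin, it
is $(z,w)\mapsto(\lambda z,\lambda^{-1}w)$. Fix an integer $b\geq1$ and blow
up successively the points $z/w^j=w=0$ for $j=0,\ldots,b-1$. Each centre is
a fixed point, so the map lifts to an automorphism $f$ of the resulting
surface $X$, with $d_1=\lambda^2$. Its Green currents and its equilibrium
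measure are the pull-backs of those of $E^2$. Near the exceptional set,
$z/w^b$ is a holomorphic map to $\mathbb P^1$.

Let $\chi\geq0$ be a smooth function on $\C$ with small support and
$\chi(0)>0$. Let $g$ be a smooth function supported in the unit disc whose
Fourier transform satisfies $\widehat g\geq0$ and $\widehat g(0)>0$, for
instance the convolution square of an even bump function. Then
$\psi:=\chi(w)\,g(z/w^b)$, extended by zero, is smooth on $X$. Let
$\varphi=\exp\big(i\,{\rm Re}(\xi z+\zeta w)\big)$ be the pull-back of a
non-trivial character. Integrating first in $z$, we find, for some constant
$c>0$,
$$I_n(\varphi,\psi)=c\int_\C\chi(w)\,|w|^{2b}\,\widehat g(\lambda^n\xi w^b)\,
\exp\big(i\,{\rm Re}(\lambda^{-n}\zeta w)\big)\,i\,dw\wedge d\overline w.$$
For large $n$, the real part of the exponential is at least $1/2$ on the
support of $\chi$. Keeping only the disc $|w|\leq c'\lambda^{-n/b}$, with
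$c'$ small, we get
$$|I_n(\varphi,\psi)|\gtrsim\lambda^{-2n-2n/b}=d_1^{-n(1+1/b)}.$$
Since $b$ is arbitrary, there is no $t>1$ such that the correlations of
smooth functions are $O\big((\max(d_{p-1},d_{p+1})/d_p)^{tn}\big)$ for all
the automorphisms in Theorem \ref{th_main}.
\end{remark}

\begin{remark}\label{rk_dominant}
{\it The existence of a dominant degree cannot be dropped.} Let $f$ be the
product of any automorphism with a translation of $E$ having dense orbits.
Every invariant probability measure of $f$ projects to the Haar measure of
$E$, which is not mixing for the translation. So $f$ has no mixing invariant
probability measure.
\end{remark}

\end{document}
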